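\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Vect}{\mathrm{Vect}}

\begin{document}

\title{Tori Detect Invertibility of Gapped Quantum Liquids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A gapped liquid is a local rule which places a gapped spin Hamiltonian on every closed triangulated $d$-manifold, so that the triangulation can be altered locally without closing the gap. We show, in every dimension, that a gapped liquid with a single ground state on the $d$-torus has a single ground state on every closed manifold. When the gaps are uniform these ground states are invertible: each, stacked with its mirror image, arises from a product state by a quasi-local evolution of bounded duration. We also show that the degeneracy of any liquid whose ground energy is local is the partition function of a topological field theory. No effective field theory, commutativity, or entanglement axiom is assumed.
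\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Summary of results}
A quantum spin system on a closed triangulated $d$-manifold $K$ is a Hamiltonian
\[
H_K=\sum_{v}h_v
\]
acting on a tensor product of finite-dimensional Hilbert spaces, one for each simplex. The term $h_v$ acts near the vertex $v$ and is determined by the triangulation near $v$. Such a system is a \emph{gapped liquid} \cite{ZW,SM} if a gap separates a narrow cluster of lowest eigenvalues from the rest of the spectrum, and if local changes of triangulation can be made without closing this gap (Def.~\ref{def:liquid}). The size $g(M)$ of the cluster, the \emph{degeneracy}, depends only on the underlying manifold\footnote{Manifolds are oriented and piecewise linear. The number $d$ is the dimension of space, so the associated field theory would have dimension $d+1$.} $M$.

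There are two standard ways to say that a liquid has no intrinsic topological order. One is that $g(M)=1$ for every $M$. The other is that its ground state is \emph{invertible}, meaning that it can be disentangled after stacking with a second state. Since Kitaev \cite{Kitaev} these conditions have been expected to agree; see also \cite{KW,Freed}. In practice the degeneracy is computed with periodic boundary conditions, so one would also like to know that the torus alone decides the matter.

Jian \cite{Jian} raised a version of the last question for topological field theories. Schommer-Pries \cite{SP} answered it for once-extended theories: such a theory is invertible as soon as its value on the torus is. To draw a conclusion about Hamiltonians from this, one needs two further principles. A gapped system should be described by an extended field theory, and invertibility of that theory should imply invertibility of the ground state. Both are working hypotheses of the subject \cite{Freed,FH}. Here we prove the statement about Hamiltonians without either of them.

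\begin{theorem*}[Th.~\ref{thm:degeneracy} and Th.~\ref{thm:main}]
Let $d\ge1$. For a gapped liquid in dimension $d$ the following are equivalent:
\begin{enumerate}
\item $g(T^d)=1$;
\item $g(M)=1$ for every closed $d$-manifold $M$.
\end{enumerate}
If the liquid is uniform, they are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{2}
\item the ground states are invertible.
\end{enumerate}
In that case the inverse of the ground state on $K$ is the ground state on the orientation reversal $\overline K$.
\end{theorem*}

\noindent \emph{Uniform} means that the gaps persist on arbitrarily large triangulations. The equivalence of (1) and (2) allows for the small splitting of ground states that is typical of topological order. Invertibility is exact, with bounds independent of the volume (Def.~\ref{def:invertible}).

When the torus is degenerate, the same method produces a field theory. For this we assume that the ground energy depends only on the local geometry of $K$, as it does, for instance, in any frustration-free model.

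\begin{theorem*}[Th.~\ref{thm:tft}]
For every gapped liquid with local energy there is a topological field theory $\cZ\colon\Cob_d\to\Vect_\C$ with $\cZ(M)=g(M)$ for all closed $d$-manifolds $M$.
\end{theorem*}

\noindent This is what the expected $(d+1)$-dimensional theory would give after reduction along a circle. We do not construct the $(d+1)$-dimensional theory itself. Nor do we treat fermions, or Hamiltonians such as fracton models which are given only on a flat lattice.

Both theorems rest on one geometric device. The collar of a hypersurface $Y$ can be drawn out into a long neck, which is a spin chain. We show that this chain has exactly $g(Y\times S^1)$ vacua, and that two necks in the same vacuum can be cut and reconnected by an operation supported on the necks. The vacua play the part that the value on $Y$ plays in an extended field theory.

\subsection{Invertible phases}
Several parts of this picture were already known or predicted.
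\begin{itemize}
\item The idea of inverting a state by doubling space and then removing handles goes back to Kitaev \cite{Kitaev}. Swingle and McGreevy \cite{SM} developed it into a physical argument that (2) implies (3), and Kong and Wen \cite{KW} argue from partition functions. We use the same geometry. What has to be proved is that the topology of space can be changed without closing the gap, and that many such changes can be made in bounded time.
\item Invertibility of states on a line is treated in \cite{KSY}. Translation-invariant Pauli stabilizer models can be analyzed by commutative algebra \cite{Haah,HFH}.
\item Invertible states in the plane have no anyons \cite{BGNW}.
\item The entanglement bootstrap \cite{SKK,SHM} derives sectors and gluing rules from exact identities between entropies, which it takes as axioms. Related recovery properties give circuits for state preparation \cite{KKR}. We also glue states with recovery channels, but we obtain the channels from the gap.
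\end{itemize}
We know of no earlier proof, for general gapped liquids with $d\ge2$, that (1) implies (2) or that (2) implies (3). Our induction on the number of circle factors follows the dimensional reduction of \cite{SP}. Combining clustering with a bound on Schmidt rank is a familiar technique for spin chains \cite{Hastings}.

\subsection{An Application: degeneracies have the Verlinde form}
For a modular tensor category of rank $k$, the Verlinde formula expresses the dimension assigned to a surface $\Sigma_h$ of genus $h$ as a sum of $k$ exponentials in $h$. The same holds with no category in sight.

\begin{corollary*}
Given a two-dimensional gapped liquid with local energy and $g(T^2)=k$, there are $\lambda_1,\dots,\lambda_k\in\C$ with
\[
g(\Sigma_h)=\lambda_1^{h-1}+\dots+\lambda_k^{h-1}\qquad(h\ge1).
\]
In particular the degeneracies in genus at most $k+1$ determine all the others.
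\end{corollary*}

\noindent Indeed $\dim\cZ(S^1)=\cZ(T^2)=k$, and $\cZ(\Sigma_h)$ is the trace of the $(h-1)$-st power of the operator assigned to a twice-punctured torus.

\subsection{Overview}
\begin{itemize}
\item Section~\ref{sec:liquids} gives the definitions and Section~\ref{sec:analytic} collects standard estimates.
\item Sections~\ref{sec:necks} and~\ref{sec:vacua} determine what a ground state looks like on a neck.
\item Section~\ref{sec:cut} shows how to cut and reconnect necks.
\item Section~\ref{sec:degeneracy} proves that (1) implies (2).
\item Section~\ref{sec:tft} constructs the field theory. It is not used afterwards.
\item Section~\ref{sec:topology} shows that, in a uniform nondegenerate liquid, any local change of topology can be made without closing the gap.
\item Section~\ref{sec:main} assembles these changes into an inverse.
\end{itemize}

\section{Gapped liquids}\label{sec:liquids}

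A \emph{lattice} is a compact oriented combinatorial manifold with a branching, that is, an ordering of the vertices of each simplex compatible with passing to faces. Its \emph{degree} is the largest number of simplices containing one vertex. Distances are measured in the $1$-skeleton. A lattice structure on the boundary of a manifold extends to the whole manifold: extend the triangulation so that the boundary is a full subcomplex \cite{Armstrong}, and order the new vertices last.

We place a qudit $\C^q$ on each simplex. A \emph{local rule} of range $r$ assigns to each vertex $v$ of each closed $d$-lattice $K$ a self-adjoint operator $h_v$ on the ball of radius $r$ about $v$, compatibly with isomorphisms of such pointed balls. We put $H_K=\sum_v h_v$ and write $E(K)$ for its least eigenvalue.

A \emph{move} is a pair $(B,B')$ of $d$-lattices with the same boundary. It changes a closed lattice $K=A\cup B$ into $K'=A\cup B'$. It is a \emph{retriangulation} if $B$ and $B'$ are PL homeomorphic relative to the boundary, preserving orientation. To compare $H_K$ with $H_{K'}$ we use the qudits of $K\cup K'$, together with auxiliary qudits regarded as lying on $B\cup B'$. To each Hamiltonian we add the term $1-|0\rangle\langle0|$ on every qudit it does not use.

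A \emph{local gapped path} of rank $g$, radius $R$ and bound $\Lambda$ is a piecewise smooth path $H(s)$, $0\le s\le1$, from $H_K$ to $H_{K'}$ such that:
\begin{itemize}
\item at most $\Lambda$ auxiliary qudits are used;
\item $\dot H(s)$ is supported within distance $R$ of $B\cup B'$ and has norm at most $\Lambda$;
\item the lowest $g$ eigenvalues of $H(s)$ are separated from the rest by at least $1/\Lambda$.
\end{itemize}

\begin{definition}\label{def:liquid}
A \emph{gapped liquid} is a sequence of local rules of a common range, indexed by $\ell=1,2,\dots$, together with a positive integer $g(M)$ for each oriented PL homeomorphism type of closed $d$-manifold. For every $b$ there must be $c,\theta,R>0$ such that the following hold for all large $\ell$ and all closed lattices $K,K'$ of degree at most $b$ with at most $\exp(\ell^\theta)$ simplices.
\begin{enumerate}
\item[(i)] $\log q$ and the norms $\|h_v\|$ are at most $\ell^c$.
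\item[(ii)] The lowest $g(K)$ eigenvalues of $H_K$ lie within $\exp(-\ell^\theta)$ of $E(K)$, and are separated from the rest by at least $\ell^{-c}$.
\item[(iii)] If $K'$ is obtained from $K$ by a retriangulation with at most $b$ simplices, then $H_K$ and $H_{K'}$ are joined by a local gapped path of rank $g(K)$, radius $R$ and bound $\ell^c$.
\end{enumerate}
The liquid has \emph{local energy} if there is a fixed $r'$ such that, in the same range, $|E(K)-E(K')|\le\exp(-\ell^\theta)$ whenever $K$ and $K'$ contain equally many pointed $r'$-balls of each isomorphism type.

The liquid is \emph{uniform} if the rule does not depend on $\ell$ and (i)--(iii) hold for lattices of all sizes, with $\ell^c$ replaced by a constant depending on $b$ and $\exp(-\ell^\theta)$ replaced by $0$.
\end{definition}

We write $\cG(K)$ for the span of the lowest $g(K)$ eigenvectors, the \emph{ground space}, and $P$ for the projection onto it. By (ii), $g$ is multiplicative under disjoint union.

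\begin{remark}
One should think of the $\ell$-th rule as a fixed microscopic Hamiltonian on the $\ell$-fold subdivision of $K$, with its spins grouped by the simplices of $K$. In a topologically ordered phase the ground states are expected to split by the volume times a factor exponentially small in $\ell$; compare \cite{BHM}. This explains the form of (ii). Note that (iii) concerns only moves which preserve the topology.
\end{remark}

\begin{example}
The Hamiltonians of unitary state sums, such as the Dijkgraaf--Witten, Levin--Wen and Walker--Wang models, are uniform liquids with local energy. In these models a retriangulation is implemented on ground spaces by a unitary $V$ supported near the move \cite{KRV,WW}. Conjugate $H_K$ along a path from $1$ to $V$, then interpolate linearly to $H_{K'}$. The two ends of the segment are non-negative and have the same kernel, so the gap stays open.
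\end{example}

Let $\cK_b$ be the class of connected closed lattices of degree at most $b$ whose balls of radius $m\ge1$ have at most $bm^b$ vertices. One such class contains all the standard triangulated tori. Let $f$ be a function which decays faster than every power. An operator is \emph{$f$-localized at $x$} if its norm is at most $f(0)$ and, for each $m\ge1$, it is within $f(m)$ of an operator supported in the ball of radius $m$ about $x$. An \emph{$f$-local evolution} is a unitary $U(1)$, where
\[
\dot U(s)=i\sum_xG_x(s)\,U(s),\qquad U(0)=1,
\]
and each $G_x(s)$ is self-adjoint and $f$-localized at the vertex $x$.

\begin{definition}\label{def:invertible}
The ground states of a uniform liquid are \emph{invertible} if for every $b$ there are $f$ and $p$ with the following property. For each $K\in\cK_b$ and each unit vector $\psi\in\cG(K)$, there is a state $\psi'$ of at most $p$ further qudits per vertex such that $\psi\otimes\psi'=U|0\cdots0\rangle$ for an $f$-local evolution $U$.
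\end{definition}

This is the finite-volume form of the definition in \cite{KSY}.

\section{Analytic observations}\label{sec:analytic}

Put $n=\lceil\ell^{\log\ell}\rceil$. Our lattices will have degree and degeneracy bounded independently of $\ell$, and size polynomial in $n$. Definition~\ref{def:liquid} therefore applies to them when $\ell$ is large. The letter $C$ denotes a quantity bounded by a power of $\ell$, so that $C=n^{o(1)}$, and we set
\[
\eta(m)=Ce^{-\sqrt m/C}.
\]
The value of $C$ may grow from line to line. For a uniform liquid it is a constant.

We write $x\approx y$ if $\|x-y\|=O(n^{-k})$ for every $k$. Here we use the operator norm for observables and the trace norm for states, and statements about observables are uniform over those of norm at most $1$. The relation survives taking roots and summing polynomially many errors. By (ii), every ground state has energy $\approx E(K)$. Conversely, a density matrix with energy $\approx E(K)$ is $\approx$ a density matrix on $\cG(K)$.

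We need three standard facts about these systems, and one about matrices.

\begin{lemma}\label{lem:flow}
Given a local gapped path as in {\rm(iii)}, there are unitaries $U(s)$ with $U(0)=1$ and $\dot U=iGU$ such that $U(1)$ carries the ground space of $H_K$ onto that of $H_{K'}$. We have $\|G(s)\|\le C$, and $G(s)$ is within $\eta(m)$ of a self-adjoint operator supported within distance $m$ of $B\cup B'$.
\end{lemma}

\begin{proof}
This is the spectral flow of \cite{HW,BMNS}. If $\gamma$ is the gap, its generator is
\[
G(s)=\int W(t)\,e^{itH(s)}\dot H(s)e^{-itH(s)}\,dt
\]
for a real function with $|W(t)|=O(e^{-\sqrt{\gamma|t|}})$. By the Lieb--Robinson bound, the conjugated operator can be localized within distance $m$ with error $Ce^{C|t|-\mu m}$, where $\mu>0$ is a constant. Split the integral at $|t|=\mu m/2C$.
\end{proof}

\begin{lemma}\label{lem:cluster}
If $a$ and $a'$ have norm at most $1$ and their supports are at distance at least $m\geq1$, then $\|Paa'P-PaPa'P\|\le|\supp a|\,\eta(m)$.
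\end{lemma}

\begin{proof}
We follow \cite{HK}. Let $\psi,\psi'\in\cG(K)$ be unit eigenvectors and put $F(t)=\langle\psi|[e^{itH}ae^{-itH},a']|\psi'\rangle$. The Fourier coefficients of $F$ at frequencies $\le-\gamma$ sum to $\langle\psi|a(1-P)a'|\psi'\rangle$, and all other frequencies are $\ge-\gamma/2$. Separate the two ranges by a smooth step function whose derivative has Fourier transform $O(e^{-\sqrt{\gamma|t|}})$. Since $F(0)=0$, the sum is bounded by a constant times $\int|F(t)|\,e^{-\sqrt{\gamma|t|}}\,dt/|t|$. Now $|F(t)|\le2$, and the Lieb--Robinson bound gives $|F(t)|\le C|\supp a|\,|t|e^{C|t|-\mu m}$. Split the integral as before.
\end{proof}

We will use Uhlmann's theorem in two forms. First, if two pure states have nearly equal marginals on a subsystem, then they are nearly related by an isometry on its complement. Second, the fidelity of those marginals is the maximum of $|\langle\psi|a|\psi'\rangle|$ over contractions $a$ on the complement. The next lemma is the usual passage from decoupling to recovery; see for example \cite{FHKK}.

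\begin{lemma}\label{lem:recovery}
Let $\psi$ be a pure state of three systems $I,F,O$ with $\psi_{IO}\approx\psi_I\otimes\psi_O$. Then there is a channel $\cR$ from $F$ to $IF$ such that $\cR(\tr_I\rho)\approx\rho$ for every state $\rho$, of any system containing $IF$, with $\rho_{IF}\approx\psi_{IF}$.
\end{lemma}

\begin{proof}
By Uhlmann's theorem there is an isometry $V\colon F\to F_1F_2$ with $V\psi\approx\chi_{IF_1}\otimes\chi'_{F_2O}$. Let $\cR$ apply $V$, discard $F_1$, prepare $\chi$, and apply a channel left inverse to $V$. This works for $\rho=\psi$. A purification of any other $\rho$ as in the statement is $\approx$ the image of $\psi$ under an isometry on $O$, and that isometry commutes with $\cR$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $\mathcal F$ be a family of self-adjoint contractions on a space of bounded dimension, with $[x,y]\approx0$ uniformly for $x,y\in\mathcal F$. Then in some orthonormal basis every member of $\mathcal F$ is $\approx$ a diagonal matrix.
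\end{lemma}

\begin{proof}
Let $\epsilon$ bound the commutators and let $g$ be the dimension. If every member is within $\sqrt\epsilon$ of a scalar, any basis will do. Otherwise the spectrum of some member has a gap of width at least $\sqrt\epsilon/g$. Split the space at this gap. Every member then has off-diagonal blocks of size $O(\sqrt\epsilon)$, so the diagonal blocks commute up to $O(\sqrt\epsilon)$. Now induct on $g$.
\end{proof}

\section{First observations about necks}\label{sec:necks}

Fix a closed $(d-1)$-lattice $Y$, not necessarily connected. Its branching determines the staircase triangulation of $Y\times[0,L]$, with vertices at integer heights. Identifying the two ends gives a lattice on $Y\times S^1$, the \emph{ring} of length $L$. We group the simplices into \emph{slices} by the height of their lowest vertex. Away from its ends $Y\times[0,L]$ is then a translation-invariant spin chain, with one interaction term $h$ of norm at most $C$ for each slice.

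\begin{lemma}\label{lem:stretch}
Let $J$ be an interval of at least $2m$ slices in a closed lattice $K$, and let $K'$ be obtained by lengthening $J$ to an interval $J'$. There are a unitary $u\colon\cG(K)\to\cG(K')$ and an isometry $V$, from the qudits of $J$ to those of $J'$ and some auxiliary qudits, such that
\[
\|V\psi-u\psi\otimes|0\rangle\|\le\eta(m)\qquad\text{for all unit }\psi\in\cG(K).
\]
\end{lemma}

\begin{proof}
Insert the slices one at a time at the midpoint. Each insertion is the retriangulation $(Y\times[0,1],Y\times[0,2])$. The $j$-th takes place at distance $m+j/2-O(1)$ or more from the complement of the interval. Apply Lemma~\ref{lem:flow} and truncate each generator to the interval. After enlarging $C$, the errors sum to at most $\eta(m)$.
\end{proof}

Write $P'$ for the projection onto $\cG(K')$. The lemma has three consequences, each valid up to an error $\eta(m)$.
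\begin{enumerate}
\item[(S1)] If $a$ is supported outside $J'$, then $u^*P'aP'u=PaP$.
\item[(S2)] If $a$ is supported on $J'$, then $u^*P'aP'u=P\tilde aP$, where $\tilde a=V^*aV$ is supported on $J$.
\item[(S3)] Any interval $J'$ carries a projection $\Pi$ of rank at most $e^{Cm}$ with $\Pi P'=P'$.
\end{enumerate}
For (S3), there is nothing to prove unless $J'$ has more than $2m$ slices. In that case shorten it to $2m$ slices and let $\Pi$ project onto the range of $\langle0|V$.

A \emph{neck} is a sublattice $Y\times[0,L]$ with $L\ge n^2$. We regard a ring of such a length as a neck without ends. A \emph{window} is an interval of $10n$ slices in a neck, at least $n$ slices from its ends. Two intervals are \emph{separated} if at least $n$ slices lie between them. If $a$ is an operator on $10n$ slices, we write $a_I$ for its copy on the window $I$.

\begin{lemma}\label{lem:transport}
For any two windows $I,I'$ of one neck, $Pa_IP\approx Pa_{I'}P$.
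\end{lemma}

\begin{proof}
We may assume that $a$ is self-adjoint. Put $x_I=Pa_IP$. Given two pairs of separated windows, we can lengthen the complementary intervals of each pair until the two configurations become identical. By (S1), the number $\tr(x_I-x_{I'})^2$ is therefore $\approx$ the same number $\delta$ for all separated pairs.

Choose pairwise separated windows $I_0,\dots,I_p$ with $p=g(K)^2+1$. The Gram matrix of the $p$ vectors $x_{I_j}-x_{I_0}$ has diagonal entries $\approx\delta$ and other entries $\approx\delta/2$, so its least eigenvalue is $\approx\delta/2$. These vectors lie in a space of dimension $g(K)^2$, so the matrix is singular and $\delta\approx0$. If $I$ and $I'$ are not separated, compare each with a distant window.
\end{proof}

By Lemma~\ref{lem:cluster}, compressions of operators on separated windows commute up to $\approx$. By Lemma~\ref{lem:transport} the same then holds for arbitrary windows. So if $K$ has a bounded number of disjoint necks, Lemma~\ref{lem:diagonal} gives an orthonormal basis of $\cG(K)$ with
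\[
\langle\psi|a_I|\psi'\rangle\approx0
\]
for distinct basis vectors $\psi,\psi'$, every $a$, and every window $I$ of these necks. We call such a basis, and each of its members, \emph{polarized}. Up to $\approx$, a polarized vector has the same marginal on all windows of a given neck. We call this marginal its \emph{window state}. By (S1) and Lemma~\ref{lem:transport}, lengthening a neck takes polarized bases to polarized bases with the same window states.

\begin{lemma}\label{lem:decouple}
Let $\psi$ be polarized and let $I$ be an interval contained in a window. Let $O$ consist of all qudits other than those of $I$ and of the $n$ slices on either side of it. Then $\psi_{IO}\approx\psi_I\otimes\psi_O$.
\end{lemma}

\begin{proof}
Let $\psi=\psi_1,\psi_2,\dots$ be the polarized basis. Define operators $X_j$ on $I$ and $X_j'$ on $O$, of trace norm at most $1$, by $\tr(X_ja)=\langle\psi|a|\psi_j\rangle$ and $\tr(X'_ja')=\langle\psi_j|a'|\psi\rangle$. Put
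\[
X=\psi_{IO}-\sum_jX_j\otimes X'_j .
\]
Lemma~\ref{lem:cluster} says that $|\tr X(a\otimes a')|\le n\,\eta(n)$ for all contractions $a,a'$.

Take the projection $\Pi$ on $I$ given by (S3) with $m=\lceil n^{1/4}\rceil$. Then $X\approx\Pi X\Pi$. Expanding in matrix units on the range of $\Pi$ gives
\[
\|\Pi X\Pi\|_1\le e^{2Cm}\,n\,\eta(n)\approx0 .
\]
Finally, $X_j\approx0$ for $j\neq1$ because the basis is polarized.
\end{proof}

This lets us fill in a missing interval. Let $\sigma$ be the window state of a polarized vector, and let $I_1,\dots,I_5$ be consecutive intervals of $n$ slices in a window. Lemmas~\ref{lem:decouple} and~\ref{lem:recovery} give a channel $\cR_\sigma$ from $I_2I_4$ to $I_2I_3I_4$ which restores $I_3$. Lemma~\ref{lem:decouple} also shows that $\sigma$ is $\approx$ a product between $I_1I_2$ and $I_4I_5$. Hence
\begin{equation}\label{eq:fill}
\cR_\sigma(\sigma_{I_1I_2}\otimes\sigma_{I_4I_5})\approx\sigma_{I_1\cdots I_5}.
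\end{equation}
The two factors on the left may be taken from unrelated places.

\section{The vacua of a neck}\label{sec:vacua}

Let $S(Y)$ be a set with $g(Y\times S^1)$ elements. We first show that the ground states of a ring can be told apart on a single window.

\begin{lemma}\label{lem:ring}
The ring of length $n^2$ has a polarized basis $(\psi_\alpha)_{\alpha\in S(Y)}$, with window states $\sigma_\alpha$, for which there are projections $Q_\alpha$ on $10n$ slices satisfying $\tr(\sigma_\beta Q_\alpha)\approx\delta_{\alpha\beta}$.
\end{lemma}

\begin{proof}
Fix a window $I$. Let $\mathcal F$ consist of the operators $PaP$, where $a$ is a self-adjoint contraction on the complement of $I$. Shorten that complement to $10n$ slices, and then lengthen $I$ until the ring has length $n^2$ again. By (S2) and (S1), one unitary takes all members of $\mathcal F$, up to $\approx$, to compressions of operators on a window of the new ring. So the members of $\mathcal F$ commute up to $\approx$.

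Choose a basis for $\mathcal F$ as in Lemma~\ref{lem:diagonal}. It is polarized, since the complement of $I$ contains a window. For $\alpha\ne\beta$ we have $\langle\psi_\alpha|a|\psi_\beta\rangle\approx0$ for all $a$ supported outside $I$. By Uhlmann's theorem the fidelity of $\sigma_\alpha$ and $\sigma_\beta$ is $\approx0$. We may therefore take $Q_\alpha$ to be the projection onto the positive part of $\sigma_\alpha-\sum_{\beta\ne\alpha}\sigma_\beta$.
\end{proof}

We fix these choices for each $Y$ and $\ell$, and call the $\sigma_\alpha$ the \emph{vacua} of $Y$. No other window states occur.

\begin{proposition}\label{pro:vacua}
Let $\psi$ be a polarized vector of any closed lattice, with window state $\sigma$ on a neck of cross-section $Y$. Then $\sigma\approx\sigma_\alpha$ for exactly one $\alpha=\alpha(\ell)\in S(Y)$.
\end{proposition}

\begin{proof}
We first compare the energy densities $e=\tr(\sigma h)$ and $e_\beta=\tr(\sigma_\beta h)$. Fix $k$, and lengthen both the neck and the ring to more than $2n^k$ slices. In $\psi$, discard $n^k$ slices from the middle of the neck and substitute the marginal of $\psi_\beta$ on as many slices. The energy changes by $n^k(e_\beta-e)+O(C)$, and it cannot drop below the least eigenvalue. Thus $e_\beta-e\ge-n^{1-k}$ for large $\ell$. The opposite substitution gives the opposite inequality. Since $k$ was arbitrary, $e\approx e_\beta$ for all $\beta$. In particular the ring of length $n^2$ has ground energy $\approx n^2e$.

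Next we bend the neck into a ring. Take the marginal of $\psi$ on $n^2-n$ slices in the middle of the lengthened neck, and place it on the ring of length $n^2$, leaving an interval $I_3$ empty. The intervals $I_1I_2$ and $I_4I_5$ beside $I_3$ come from distant parts of the neck, so by Lemma~\ref{lem:decouple} they are $\approx$ in a product state. Apply $\cR_\sigma$ and call the result $\rho$. Each interaction term either lies in $I_1\cdots I_5$, where \eqref{eq:fill} applies, or is untouched by $\cR_\sigma$. So $\rho$ has energy $\approx n^2e$, and is $\approx$ a density matrix on the ground space of the ring.

Put $p_\alpha=\langle\psi_\alpha|\rho|\psi_\alpha\rangle$. On an untouched window we find $\sigma\approx\sum_\alpha p_\alpha\sigma_\alpha$. Now measure $Q_\alpha$ on two separated untouched windows. Computed in the ring, using Lemma~\ref{lem:cluster}, the probability that both outcomes are $1$ is $\approx p_\alpha$. Computed in $\psi$, using Lemma~\ref{lem:decouple}, it is $\approx p_\alpha^2$. Hence one $p_\alpha$ is $\approx1$ and the others are $\approx0$.
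\end{proof}

\section{Cutting and pasting}\label{sec:cut}

Let $K$ have disjoint necks with cross-sections $Y_1,\dots,Y_p$. By Proposition~\ref{pro:vacua}, each member of a polarized basis has a \emph{label} $\alpha=(\alpha_1,\dots,\alpha_p)$ with $\alpha_j\in S(Y_j)$. Let $N(K;\alpha)$ be the number of basis vectors with label $\alpha$. By Lemma~\ref{lem:cluster},
\begin{equation}\label{eq:N}
N(K;\alpha)\approx\tr(PQ_{\alpha_1}\cdots Q_{\alpha_p}),
\end{equation}
where $Q_{\alpha_j}$ is placed on any window of the $j$-th neck. So for large $\ell$ this number does not depend on the basis.

Suppose that $Y_1=Y_2=Y$. Cut the first two necks in the middle, and join the first half of each to the second half of the other. Call the result $K'$.

\begin{proposition}\label{pro:swap}
Assume either that the liquid has local energy or that $g(Y\times S^1)=1$. Let $\alpha$ be a label with $\alpha_1=\alpha_2$. There is a channel $\Gamma$, acting only on the two necks, which takes each polarized vector with label $\alpha$ to $\approx$ a density matrix on $\cG(K')$. Moreover $N(K;\alpha)=N(K';\alpha)$ for large $\ell$.
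\end{proposition}

\begin{proof}
Put $\sigma=\sigma_{\alpha_1}$, and mark intervals $I_1,\dots,I_5$ at the middle of each of the two necks. Let $\Gamma$ discard both copies of $I_3$, reconnect the necks, and fill both gaps using $\cR_\sigma$.

Let $\psi$ be a basis vector with label $\alpha$. By Lemma~\ref{lem:decouple} and \eqref{eq:fill}, the marginal of $\Gamma(\psi)$ on each new copy of $I_1\cdots I_5$ is $\approx\sigma$. Every term of $H_{K'}$ not contained in one of these is an untouched term of $H_K$. So $\Gamma(\psi)$ has energy $\approx E(K)$.

We claim that $E(K')\approx E(K)$. With local energy this holds because $K$ and $K'$ contain the same balls. If $g(Y\times S^1)=1$, then every basis vector has $\alpha_1=\alpha_2$. The previous paragraph then shows that $E(K')\le E(K)$ up to $\approx$, and we may exchange $K$ and $K'$. This proves the claim, and with it the first assertion.

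On windows away from the cuts, $\Gamma(\psi)$ agrees with $\psi$. Hence $\Gamma(\psi)\approx\rho_\psi$ for a density matrix $\rho_\psi\le P'_\alpha$, where $P'_\alpha$ projects onto the span of the basis vectors of $K'$ with label $\alpha$.

We can also undo $\Gamma$. Discard both copies of $I_2I_3I_4$, restore the original connections, and refill these intervals by Lemmas~\ref{lem:decouple} and~\ref{lem:recovery}. Everything that $\Gamma$ acted on has been discarded, so this channel $\Gamma'$ satisfies $\Gamma'\Gamma(\psi)\approx\psi$ for each basis vector with label $\alpha$. The positive operators $F_\psi=\Gamma'^*(|\psi\rangle\langle\psi|)$ have sum at most $1$, and so
\[
N(K;\alpha)\approx\sum_\psi\tr(F_\psi\rho_\psi)\le\tr P'_\alpha=N(K';\alpha).
\]
The reverse inequality follows by symmetry.
\end{proof}

\section{The main theorem, degeneracy version}\label{sec:degeneracy}

\begin{theorem}\label{thm:degeneracy}
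If a gapped liquid has $g(T^d)=1$, then $g(M)=1$ for every closed $d$-manifold $M$.
\end{theorem}

\begin{proof}
For a closed $m$-manifold $M$ put $g_m(M)=g(T^{d-m}\times M)$. We show by induction that $g_m=1$ for $1\le m\le d$. The case $m=1$ is the hypothesis, since $g$ is multiplicative.

Let $m\ge2$. For every closed $(m-1)$-manifold $Y$ we know that $g(T^{d-m}\times Y\times S^1)=1$. So Proposition~\ref{pro:swap} applies to necks with cross-section $T^{d-m}\times Y$, and gives
\begin{equation}\label{eq:swap}
g_m(A\cup_YB)\,g_m(A'\cup_YB')=g_m(A\cup_YB')\,g_m(A'\cup_YB).
\end{equation}
All four factors are positive integers. If the two on the left equal $1$, then so do the two on the right.

The manifold $X=S^1\times S^{m-1}$ has $g_m(X)=g_{m-1}(S^{m-1})=1$. Cutting and pasting along the boundaries of two discs changes $X\sqcup X$ into $(X\#X)\sqcup S^m$. Hence $g_m(S^m)=1$.

Now suppose that $A\cup B'$ is obtained from $A\cup B$ by a surgery, so that $B=S^k\times D^{m-k}$ and $B'=D^{k+1}\times S^{m-k-1}$. Take $A'=\overline B$, for which $A'\cup B'=S^m$. By \eqref{eq:swap}, if $g_m(A\cup B)=1$ then $g_m(A\cup B')=1$.

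Finally, for any closed $M$, a handle decomposition of $M\times[0,1]$ produces $M\sqcup\overline M$ from a union of spheres by surgeries and deletions of spheres. Thus $g_m(M)g_m(\overline M)=1$.
\end{proof}

\section{The field theory of a liquid}\label{sec:tft}

Let $\Cob_d$ be the category of closed oriented PL $(d-1)$-manifolds and PL bordisms.

\begin{theorem}\label{thm:tft}
For every gapped liquid with local energy there is a symmetric monoidal functor $\cZ\colon\Cob_d\to\Vect_\C$ with $\cZ(M)=g(M)$ for all closed $d$-manifolds $M$.
\end{theorem}

\begin{proof}
Choose one lattice $Y$ in each homeomorphism type of connected closed oriented $(d-1)$-manifold. It suffices to define $\cZ$ on disjoint unions of these. A \emph{piece} is an isomorphism class of connected bordism in which each boundary component is identified with some $Y$ and labeled by an element of $S(Y)$. A finite multiset $x$ of pieces is \emph{balanced} if each pair $(Y,\alpha)$ occurs equally often as an incoming and as an outgoing boundary.

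Given a balanced $x$, triangulate its pieces and join outgoing to incoming boundaries with equal labels by necks. This gives a closed lattice $K$ with a label $\alpha$. Let $N(x)$ be the limit of the bounded integers $N(K;\alpha)$ along a fixed non-principal ultrafilter on the set of $\ell$. By \eqref{eq:N} and Lemmas~\ref{lem:flow} and~\ref{lem:stretch}, it is unchanged by retriangulating the pieces and by lengthening or shortening product regions. By Proposition~\ref{pro:swap} it does not depend on how the boundaries are matched. Clearly $N(x+y)=N(x)N(y)$ for balanced $x$ and $y$.

Call a piece \emph{live} if it occurs in a balanced multiset with $N>0$. Any multiset $x$ of live pieces is contained in a balanced $y$ with $N(y)>0$. If $x$ is itself balanced, then so is $y-x$, and hence $N(x)>0$. Thus $\log N$ is additive on the balanced multisets of live pieces. Since $\mathbb R$ is divisible, it extends to a homomorphism $\log w$ on the free abelian group generated by the live pieces. Put $w=0$ on the other pieces, and extend $w$ multiplicatively to all multisets. Then $N(x)=w(x)$ for every balanced $x$.

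Set $\cZ(Y)=\C^{S(Y)}$. For a bordism $W$, let $W_{\alpha\beta}$ be the multiset of its components, with incoming labels $\alpha$ and outgoing labels $\beta$, and let $\cZ(W)$ have matrix entries $w(W_{\alpha\beta})$. This is compatible with disjoint unions and permutations, and it gives $\cZ(M)=g(M)$ for closed $M$. A cylinder with two different labels is not live, by Lemma~\ref{lem:transport}. A cylinder with equal labels has $w=1$, by Lemma~\ref{lem:ring}. So $\cZ$ preserves identities.

It remains to show that
\[
w\big((W'\circ W)_{\alpha\gamma}\big)=\sum_\beta w(W_{\alpha\beta}+W'_{\beta\gamma}).
\]
Summing $N$ over the labels of a neck amounts to forgetting that neck. So the equation holds after multiplication by $w(x)$, for any multiset $x$ which balances the outer labels $\alpha$ and $\gamma$. If some term on either side is non-zero, then it consists of live pieces, and we may choose $x$ with $w(x)>0$. Otherwise both sides vanish.
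\end{proof}

\section{Changing the topology}\label{sec:topology}

From now on the liquid is uniform. In Sections~\ref{sec:analytic}--\ref{sec:cut}, the bound on the size of a lattice outside its necks served only to make Definition~\ref{def:liquid} applicable. The errors depend on the degree, the degeneracy, and the cross-sections and lengths of the necks, but not on that size. For a uniform liquid they are therefore uniform in the rest of the lattice.

\begin{proposition}\label{pro:surgery}
Suppose that a uniform liquid has $g(M)=1$ for all $M$. Fix any move $(B,B')$ and any $b$. There are $R$ and $\Lambda$ such that, whenever the move relates lattices $K$ and $K'$ of degree at most $b$, the Hamiltonians $H_K$ and $H_{K'}$ are joined by a local gapped path of rank $1$, radius $R$ and bound $\Lambda$.
\end{proposition}

\begin{proof}
Let $Y=\partial B$, and write $A|B$ for $A\cup(Y\times[0,n^2])\cup B$. For fixed $n$, inserting this collar is a retriangulation of $B$, and likewise of $B'$. So it suffices to join $H_{A|B}$ to $H_{A|B'}$, with uniform radius and bound, for one value of $n$ which is independent of $A$. Let $\psi$ and $\psi'$ be their ground states.

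Apply Proposition~\ref{pro:swap} to $(A|B)\sqcup(\overline B|B')$, which it reconnects to $(A|B')\sqcup(\overline B|B)$. Both lattices have unique ground states, and $\Gamma$ does not act on $A$. Hence $\psi_A\approx\psi'_A$, uniformly in $A$. (If $Y$ is empty these marginals are equal.) By Uhlmann's theorem there is a unitary $V$, acting on the $O(n^2)$ qudits outside $A$, with
\[
\epsilon=\|V\psi-\psi'\|\approx0 .
\]

Write $V=e^{iX}$ with $\|X\|\le\pi$. The first part of our path conjugates $H_{A|B}$ by $e^{isX}$, which leaves the spectrum unchanged. The second part is the line segment from $VH_{A|B}V^*$ to $H_{A|B'}$. The difference $D=H_{A|B'}-VH_{A|B}V^*$ is supported near the complement of $A$ and has norm $O(n^2)$.

Let $H_0$ and $H_1$ be the two ends of the segment, shifted to have least eigenvalue $0$. Let $\gamma$ be a lower bound for their gaps which is independent of $A$ and $n$. We have
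\[
\langle V\psi|H_1|V\psi\rangle+\langle\psi'|H_0|\psi'\rangle=\langle V\psi|D|V\psi\rangle-\langle\psi'|D|\psi'\rangle\le2\epsilon\|D\|.
\]
So the least eigenvalue of $(1-s)H_0+sH_1$ is at most $2\epsilon\|D\|\approx0$. On the orthogonal complement of $V\psi$, the quadratic forms of $H_0$ and $H_1$ are both at least $\gamma(1-\epsilon^2)$. By the min-max principle so is the second eigenvalue of $(1-s)H_0+sH_1$. For a sufficiently large $n$ the gap is therefore at least $\gamma/2$.
\end{proof}

\section{The main theorem, uniform version}\label{sec:main}

We will build $K\sqcup\overline K$ out of the empty lattice. A \emph{round} is a set of moves which can be performed one at a time, in any order.

\begin{lemma}\label{lem:rounds}
Let $K$ be a closed lattice of degree at most $b$. One can pass from the empty lattice to $K\sqcup\overline K$ in boundedly many rounds, using moves of bounded size and lattices of bounded degree. The simplices which occur can be assigned to vertices of $K$, boundedly many to each, so that simplices which meet, or belong to one move, are assigned to vertices a bounded distance apart. All bounds depend only on $b$.
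\end{lemma}

\begin{proof}
Let $W=K\times[0,1]$. Let $W''$ be its second barycentric subdivision, with barycenters ordered by dimension. For each simplex $\tau$ of $W$, let $D_\tau$ be the closed star of its barycenter in $W''$. The union of the $D_\tau$ over a subcomplex of $W$ is a regular neighborhood, hence a manifold, and the $D_\tau$ with $\tau$ of a given dimension are disjoint \cite[Ch.~3 and~6]{RS}. Adjoin them in order of increasing dimension. Each changes the boundary of the union by a move, which replaces the attaching region by the rest of $\partial D_\tau$. After $d+2$ rounds the boundary is $K''\sqcup\overline K{}''$.

A barycentric subdivision consists of $d$ rounds of stellar subdivisions, in order of decreasing dimension. In the intermediate lattices we order the old vertices first and then the barycenters by dimension. Reversing this process twice leads to $K\sqcup\overline K$. Finally, assign each simplex to a vertex of a simplex of $K$ over which it lies.
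\end{proof}

Proposition~\ref{pro:surgery} controls the gap only when the moves are made one at a time, and the total time would then grow with the volume. The following variant of the Lieb--Robinson argument removes this growth when the moves are far apart.

\begin{lemma}\label{lem:parallel}
Fix $b$ and the constant in $\eta$. There are $R$ and a rapidly decaying $f$ with the following property. Let $K\in\cK_b$, and let $x_1,\dots,x_p$ be vertices at mutual distance at least $R$. Suppose that $\dot U_j=iG_jU_j$ and $U_j(0)=1$, where $G_j(s)$ is self-adjoint and $\eta$-localized at $x_j$. Then $U_p(1)\cdots U_1(1)$ is an $f$-local evolution.
\end{lemma}

\begin{proof}
The path $U_p(s)\cdots U_1(s)$ has generator $\sum_jT_jG_jT_j^*$, where $T_j=U_p(s)\cdots U_{j+1}(s)$. So it suffices to show that conjugation by any such product $T$ preserves localization, uniformly.

Take $R$ even. Enlarge $\{x_j\}$ to a maximal set of \emph{centers} at mutual distance at least $R$, and partition the vertices into cells by nearest center. Using conditional expectations onto balls, write
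\[
G_j=G_j^0+\sum_{m\ge R/2}G_{j,m},\qquad\|G_{j,m}\|\le4\eta(m-1).
\]
Here $G_j^0$ is supported in the cell of $x_j$, and $G_{j,m}$ in the ball of radius $m$ about $x_j$. The unitary $T$ is the endpoint of an evolution in which the $G_j$ act one after another, each for time at most $1$.

Let $a$ be a contraction and let $a(t)$ be its conjugate under this evolution. For a cell $c$, let $\phi(c)$ be the supremum of $\|[a(t),y]\|$ over all $t$ and all contractions $y$ on $c$. Let $\phi_0(c)$ be the same supremum at $t=0$. Averaging over the unitaries of a cell changes $a(t)$ by at most $\phi(c)$. Hence $\|[a(t),z]\|\le2\|z\|\sum_{c'}\phi(c')$ for any $z$, the sum being over the cells which meet $\supp z$.

Fix $c$, and split the generator as $G'+G''$, where $G''$ collects the terms $G_{j,m}$ whose balls meet $c$. Evolution by $G'$ preserves the algebra of $c$. If $y(t)$ evolves by $G'$, then
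\[
\tfrac{d}{dt}[a,y]=i[G',[a,y]]+i[[G'',a],y].
\]
The first term preserves the norm. Integrating the second gives
\[
\phi(c)\le\phi_0(c)+16\sum_{j,m,c'}\eta(m-1)\,\phi(c'),
\]
where the sum is over triples for which $m\ge R/2$ and the ball of radius $m$ about $x_j$ meets both $c$ and $c'$. For given $m$ there are at most $b^2(6m)^{2b}$ such triples, and the centers of $c$ and $c'$ are within $6m$ of each other.

Let $\nu(c)=\exp(\delta(c)^{1/4})$, where $\delta(c)$ is the distance from the center of $c$ to $\supp a$. Choose $R$ so large that
\[
16\sum_{m\ge R/2}b^2(6m)^{2b}\,e^{(6m)^{1/4}}\eta(m-1)\le\tfrac12 .
\]
Then $\max\nu\phi\le2\max\nu\phi_0\le4e^{R^{1/4}}$.

Suppose now that $a$ is supported in the ball of radius $m$ about $x$. Average $TaT^*$ over all cells with center at distance at least $2m$ from $x$. The result is supported within $2m+R$ of $x$, and differs from $TaT^*$ by at most
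\[
4e^{R^{1/4}}\sum_{k\ge2m}bk^be^{-(k/2)^{1/4}}.
\]
This decays faster than every power of $m$. Applying it to the truncations of $G_j$ gives the required $f$.
\end{proof}

\begin{theorem}\label{thm:main}
The ground states of a uniform gapped liquid are invertible if and only if $g(T^d)=1$. In that case the ground state on $\overline K$ is an inverse of the ground state on $K$.
\end{theorem}

\begin{proof}
Suppose that $g(T^d)=1$. Then $g(M)=1$ for all $M$ by Theorem~\ref{thm:degeneracy}. Let $K\in\cK_b$ and take the rounds of Lemma~\ref{lem:rounds}. Only finitely many types of move occur as $K$ ranges over $\cK_b$, so Proposition~\ref{pro:surgery} provides local gapped paths with a common radius and bound. Place all the qudits involved at their assigned vertices of $K$; there are boundedly many at each. By Lemma~\ref{lem:flow}, each move takes the current ground state to the next by a unitary whose generator is $\eta$-localized at a vertex of $K$. The constant in $\eta$ depends only on $b$.

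Since the degree is bounded, each round can be divided into boundedly many rounds in which the moves are at mutual distance at least $R$. By Lemma~\ref{lem:parallel} each of these is implemented by an $f$-local evolution. Concatenating them and rescaling time gives a single such evolution, with $f$ multiplied by a constant. On the empty lattice every qudit is in the state $|0\rangle$. So this evolution takes $|0\cdots0\rangle$ to $\psi_K\otimes\psi_{\overline K}\otimes|0\cdots0\rangle$, as required.

Conversely, suppose that $g(T^d)\ge2$. Apply Lemma~\ref{lem:ring} to a lattice $Y$ on $T^{d-1}$. The rings of length $n^2$ all lie in one class $\cK_b$. Choose $\alpha\ne\beta$, and let $Q$ and $Q'$ be copies of $Q_\alpha$ on two separated windows. In the ground state $(\psi_\alpha+\psi_\beta)/\sqrt2$ we have
\[
\langle QQ'\rangle-\langle Q\rangle\langle Q'\rangle\approx\tfrac12-\tfrac14 .
\]
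In a state produced from a product state by an $f$-local evolution, connected correlations are bounded by the sizes of the supports times a rapidly decaying function of their distance \cite{NOS}. Here the sizes are $O(n)$ and the distance is at least $n$, so the left side would tend to $0$. Hence these ground states are not invertible.
\end{proof}

\end{document}
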